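# Orientable elliptic systems: symmetry and decoupling up to dimension eight, and a counterexample in dimension nine

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $H\in C^2(\mathbb R^m)$ and $N\ge2$, and consider
$$\Delta u=\nabla H(u),\qquad u:\mathbb R^N\to\mathbb R^m. \tag{1}$$
Subscripts on $H$ denote partial derivatives. Up to sign changes, $H$ is *orientable* in the sense of [GP] if $H_{ij}<0$ for $i\ne j$. A solution is then *$H$-monotone* if $\partial_Nu_i>0$ for all $i$.

Ghoussoub and Pass [GP] proved that a bounded $H$-monotone solution satisfies decoupled equations $\Delta u_i=\partial_pV_i(u_i,x')$, where $x=(x',x_N)$ and the $V_i(\cdot,x')$ are Kantorovich potentials for $H$. The dependence on $x'$ disappears if the $u_i$ have common level sets, and they conjectured that this always happens. Fazly and Ghoussoub [FG] conjectured that the level sets are hyperplanes when $N\le8$.

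### Previous results

For general orientable systems both conjectures are known for $N\le3$ [FG]. The higher-dimensional results that I know concern particular systems. Examples are the Gross–Pitaevskii system with uniform limits [FSS], and linearly growing minimizers for $H=p_1^2p_2^2/2$ [W2].

For $m=1$, arbitrary nonlinearities are covered for $N\le3$ [AAC]. For nondegenerate double wells, Savin [S] proved that minimizers are one-dimensional for $N\le7$, and that monotone solutions with pointwise limits $\pm1$ are one-dimensional for $N\le8$; see also [W1]. For wells degenerating like a power, density estimates were proved in [DFV, SZ].

For the scalar Allen–Cahn equation, recent preprints remove the limit assumption for $N=4$ [C+, L+], and its removal for $N\le8$ has been announced [O]. Scalar counterexamples in higher dimensions were constructed in [PKW, LWW]. They do not address common level sets.

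### New results

We order $\mathbb R^m$ componentwise, and $p<p'$ means strict inequality in every component. Write $Q=[a,b]=\prod_i[a_i,b_i]$.

**Theorem 1.** Let $N\le8$, and let $u$ solve (1) with $\partial_Nu_i>0$ for all $i$. Suppose that for each $x'$, $u(x',x_N)$ tends to $a$ as $x_N\to-\infty$ and to $b$ as $x_N\to+\infty$. Assume $H_{ij}<0$ on $Q$ for $i\neq j$. If $m\ge2$, assume also that $H|_Q$ has finitely many minimum points.

Then $u(x)=g(\nu\cdot x)$ for a single unit vector $\nu$. Moreover, there are $V_i\in C^1[a_i,b_i]$, independent of $x$, such that
$$\Delta u_i=V_i'(u_i),\qquad \tfrac12|\nabla u_i|^2=V_i(u_i),\qquad \sum_iV_i(p_i)\le H(p)-H(a)\quad\text{on }Q,$$
with equality in the last inequality on the range of $u$.

No nondegeneracy, convexity or growth condition is imposed at the minima. For $m=1$, the theorem extends Savin's result to $\Delta u=f(u)$ for every $f\in C^1$.

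Theorem 1 follows from a classification of minimizers under the following hypothesis.

**(H)** $H_{ij}<0$ on $Q$ for $i\ne j$. The corners $a<b$ are critical points of $H$, and $H(a)=H(b)=\min_QH=0$. The set $Z=\{H=0\}\cap Q$ of *wells* is finite.

A *minimizer* is a $Q$-valued solution that minimizes $E(u)=\int\frac12|\nabla u|^2+H(u)$ among its compactly supported $Q$-valued perturbations.

**Theorem 2.** Assume (H), and let $u$ be a nonconstant minimizer in $\mathbb R^N$. Suppose that $N\le7$, or that $N=8$ and $\partial_Nu\ge0$. Then $u(x)=g(\nu\cdot x)$, where $g'>0$ and $g$ joins two consecutive wells.

**Theorem 3.** Let $m\ge2$, $\mathbf 1=(1,\dots,1)$, $Q=[-\mathbf 1,\mathbf 1]$, $W(s)=(1-s^2)^2/4$, and
$$H(p)=\sum_i i\,W(p_i)+\tfrac12\sum_{i<j}(p_i-p_j)^2 .$$
This $H$ satisfies (H) and has a minimizer in $\mathbb R^8$ that is not one-dimensional. For every $N\ge9$ it has a bounded $H$-monotone minimizer whose components do not have common level sets. This solution satisfies no system of the form $\Delta u_i=f_i(u_i)$, $1\le i\le m$.

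Thus the Ghoussoub–Pass conjecture is false. For monotone minimizers under (H), it holds exactly up to dimension eight. I do not settle the case $4\le N\le8$ without a limit or minimality assumption, and I do not claim that the example has constant limits.

The main tool is inequality (7) below. It comes from applying the Kantorovich decoupling of [GP] to a damped one-dimensional profile, which yields a calibration in the spirit of [AAC]. It replaces the density estimates of [CC] and the Harnack inequality of [S]. Comparison with curved one-dimensional profiles and harmonic approximation follow the strategy of De Giorgi and Savin.

## 2. One-dimensional profiles

In Sections 2–5 we assume (H) and set $n=N-1$. We use the following standard consequences of $H_{ij}<0$.

First,
$$H(p\wedge p')+H(p\vee p')\le H(p)+H(p'), \tag{2}$$
strictly if $p,p'$ are incomparable. The weak inequality also holds for $E$.

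Second, the strong maximum principle (SMP) holds. Two ordered solutions coincide or are strictly ordered. A nonnegative solution of the linearized system is zero or positive.

Third, $H_i\le0$ on the face $\{p_i=a_i\}$ of $Q$, with equality only at $a$, and symmetrically on $\{p_i=b_i\}$. Hence $Q$-valued minimizers of Dirichlet problems solve (1). Also, wells other than $a,b$ are interior to $Q$, so all wells are critical points. By (2) and SMP they form a strictly increasing chain.

Entire $Q$-valued solutions have bounded gradient. Comparison with a well therefore gives, for minimizers,
$$E(u;B_R(x))\le CR^n\qquad(R\ge1). \tag{3}$$

The next lemma is the Kantorovich inequality used in [GP].

**Lemma 1.** Let $G:\mathbb R\to Q$ be Lipschitz and nondecreasing, and define $V_i(G_i(t))=\int_{-\infty}^tH_i(G)G_i'$. Then
$$H(p)-H(G(-\infty))\ge\sum_iV_i(p_i)\quad\text{on }[G(-\infty),G(+\infty)],$$
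with equality on the curve $G$.

*Proof.* Write $p_i=G_i(t_i)$ with $t_i\in[-\infty,\infty]$. For a.e. $t$,
$$\frac d{dt}H(G\wedge p)=\sum_{i:\,t<t_i}H_i(G\wedge p)G_i'\ge\sum_{i:\,t<t_i}H_i(G)G_i'.$$
Integrate. Equality on the curve is the chain rule. ∎

A *heteroclinic* is a nonconstant nondecreasing solution $g:\mathbb R\to Q$ of $g''=\nabla H(g)$ whose limits are wells.

**Lemma 2.** A heteroclinic satisfies $g'>0$ and $V_i(g_i)=\frac12g_i'^2$. It joins consecutive wells, which determine it up to translation. Its energy is $\sigma=\int|g'|^2<\infty$.

*Proof.* SMP gives $g'>0$. Put $w_i=g_i'\circ g_i^{-1}$. The equation gives $V_i=\frac12w_i^2$. By Lemma 1, $H>0$ in the open box between the limits of $g$, so these are consecutive wells. Also $E(g)=\int|g'|^2=\sum_i\int w_i(p)\,dp$.

If $\tilde g$ is another heteroclinic joining the same wells, Lemma 1 gives
$$E(\tilde g)\ge E(g)+\tfrac12\sum_i\int(\tilde g_i'-w_i(\tilde g_i))^2.$$
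By symmetry $E(\tilde g)=E(g)$, so $\tilde g_i=g_i(\cdot-t_i)$. Thus $\tilde g$ touches $g(\cdot-\min_it_i)$ from below, and SMP gives equality. ∎

Call $\gamma\in(a_1,b_1)$ *admissible* if it is not the first coordinate of a well.

**Lemma 3.** Fix an admissible $\gamma$. For small $\kappa>0$ and $T=1/\kappa$, there are $\lambda\in\mathbb R$ and a nondecreasing Lipschitz curve $G:\mathbb R\to Q$ with the following properties.

(i) $G$ is constant on $(-\infty,-T]$, $G=b$ on $[T,\infty)$, and $G_1(0)=\gamma$.

(ii) For $t<T$, $t\ne0$,
$$\tfrac12G_i'(t)^2+\kappa\int_{-\infty}^tG_i'^2=\int_{-\infty}^tH_i(G)G_i'+\lambda1_{\{i=1,\ t>0\}}. \tag{4}$$

(iii) As $\kappa\to0$, we have $\lambda=O(\kappa)$, and $(G,G')\to(g,g')$ locally uniformly, where $g$ is the heteroclinic with $g_1(0)=\gamma$.

(iv) If $g(+\infty)=b$, then $\lambda/\kappa\to\sigma$.

*Proof.* Minimize
$$J=\int_{-T}^Te^{\kappa t}\big(\tfrac12|G'|^2+H(G)\big)\,dt$$
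among nondecreasing $Q$-valued $H^1$ curves with $G_1(0)=\gamma$ and $G(T)=b$. Extend the minimizer by constants. The minimum is bounded as $\kappa\to0$.

Regard the functions $G_i'\ge0$ as the unknowns. For $i\ne1$ the constraint is $\int G_i'\le b_i-a_i$. For $i=1$ the constraints are $\int_{-T}^0G_1'\le\gamma-a_1$ and $\int_0^TG_1'=b_1-\gamma$. The first-order condition is
$$e^{\kappa t}G_i'(t)=\Big(\mu_i+\int_{-T}^te^{\kappa s}H_i(G)\,ds\Big)^+.$$
Here $\mu_i\le0$ is constant, except that $\mu_1$ takes another constant value, of either sign, on $(0,T)$.

Thus $G_i'$ is Lipschitz on $(-T,T)$, apart from a jump of $G_1'$ at $0$. It vanishes at $-T$, and $G_i''+\kappa G_i'=H_i(G)$ where $G_i'>0$, apart from that jump. This gives (4), with $\lambda$ the jump of $\frac12G_1'^2$.

Put $P=\frac12|G'|^2-H(G)$. Choose $t_\pm$ with $T/2<\pm t_\pm<T$, where $|P|$ is at most its average over the corresponding interval. Then $P(t_\pm)=O(\kappa)$. Summing (4) gives
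$$\lambda=P(t_+)-P(t_-)+\kappa\int_{t_-}^{t_+}|G'|^2=O(\kappa). \tag{5}$$
So $G'$ and, off $0$, $G''$ are uniformly bounded on $(-T,T)$, and the jump tends to zero. Any subsequential limit $g$ is nondecreasing and $C^{1,1}$. It has finite energy, so it joins two wells, and these are distinct because $\gamma$ is admissible. It satisfies $g_i''=H_i(g)$ where $g_i'>0$.

Let $I$ be a maximal interval, possibly a point, on which $g_i'=0$. Since $H_{ij}<0$, the function $H_i(g)$ is nonincreasing on $I$. A finite left endpoint of $I$ is a limit of points where $g_i'>0>g_i''$, so $H_i(g)\le0$ there. Likewise $H_i(g)\ge0$ at a finite right endpoint. At an infinite endpoint $H_i(g)$ tends to $0$. Hence $H_i(g)=0$ on $I$. So $g$ is a heteroclinic, and Lemma 2 gives (iii).

If $g(+\infty)=b$, truncations of $g$ are competitors and give $\limsup J\le\sigma$. By local convergence, the energy of $G$ in $\{L<|t|<T\}$ tends to zero as $\kappa\to0$ and then $L\to\infty$. Hence $P(t_\pm)=o(\kappa)$, and (5) gives (iv). ∎

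## 3. A calibration inequality and a density lemma

Let $u$ be a nonconstant minimizer, so that $a<u<b$. With $G$ as in Lemma 3, define
$$w_i(G_i(t))=G_i'(t-),\qquad \Phi_i(G_i(t))=\int_{-\infty}^tG_i'^2\qquad(t\le T).$$
Extend both by zero below $G_i(-\infty)$. Then $\Phi_i'=w_i$ a.e., and $\Phi_i$ is strictly increasing on the range of $G_i$.

A *test domain* consists of a smooth bounded open set $K$, a small number $\kappa>0$, and a Lipschitz vector field $\xi$ on $\mathbb R^N$ such that
$$|\xi|\le1,\qquad \xi=\nabla d\ \text{ on }\{|d|<2/\kappa\},\qquad|\operatorname{div}\xi|\le\kappa/2 .$$
Here $d$ is the signed distance to $\partial K$, negative in $K$. Put
$$q_i=\tfrac12|\nabla u_i|^2+\tfrac12w_i(u_i)^2-w_i(u_i)\,\xi\cdot\nabla u_i .$$
Then
$$q_i\ge\tfrac12|\nabla u_i-w_i(u_i)\xi|^2,\qquad q_i\ge w_i(u_i)\big(|\nabla u_i|-\xi\cdot\nabla u_i\big). \tag{6}$$

**Lemma 4.** For $-T\le s\le0$, let $v=G(d-s)$ and $A_i=\{u_i>v_i\}$. Then
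$$\sum_i\int_{A_i}q_i+\int(\kappa-\operatorname{div}\xi)\sum_i\big(\Phi_i(u_i)-\Phi_i(v_i)\big)^+\le\lambda\,\big|\{u_1>\gamma,\ d<s\}\big|. \tag{7}$$

*Proof.* Outside a bounded set $v=b$, so $u\wedge v$ is a competitor for $u$. By minimality and (2), $U=u\vee v$ satisfies $E(U)\le E(v)$.

By (4), the potentials of Lemma 1 are
$$V_i(p)=\tfrac12w_i(p)^2+\kappa\Phi_i(p)-\lambda1_{\{i=1,\ p>\gamma\}}.$$
Since $v$ takes values on the curve $G$, Lemma 1 gives $H(U)-H(v)\ge\sum_i(V_i(U_i)-V_i(v_i))$.

Almost everywhere on $A_i$ we have $\nabla v_i=w_i(v_i)\xi$ and $|\nabla v_i|=w_i(v_i)$. Hence, on $A_i$,
$$\tfrac12\big(|\nabla u_i|^2-|\nabla v_i|^2+w_i(u_i)^2-w_i(v_i)^2\big)=q_i+\xi\cdot\nabla\big(\Phi_i(u_i)-\Phi_i(v_i)\big).$$
Insert these facts in $E(U)-E(v)\le0$, and integrate by parts against the compactly supported functions $\Phi_i(U_i)-\Phi_i(v_i)$. Finally, $\{U_1>\gamma\ge v_1\}=\{u_1>\gamma,\ d\le s\}$. ∎

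The next lemma turns smallness in measure into a pointwise bound, uniformly in the aspect ratio of a cylinder. Sequence indices are suppressed, and $\xi'$ denotes the first $n$ components of $\xi$.

**Lemma 5.** Fix an admissible $\gamma$ and constants $\delta_0,C_0>0$. Consider a sequence of nonconstant minimizers, test domains, and numbers $R$, $\delta$, $\varepsilon=\delta/R$, with
$$\kappa\to0,\qquad\delta_0\le\delta\le\min(R,1/\kappa),\qquad\kappa\le C_0\delta/R^2.$$
Suppose that $D=\{|x'|<C_0R,\ |x_N|<C_0\delta\}$ contains $\{u_1>\gamma\}\cap K$, that $|\xi'|\le C_0\varepsilon$ on $D$, and that
$$|\{u_1>\gamma\}\cap K|=o(\delta R^n).$$
Then for each $\theta\in(0,1]$, eventually $u_1<\gamma$ on $\{d<-\theta\delta\}$.

*Proof.* Put $M(s)=|\{u_1>\gamma,\ d<s\}|$. For $0<\ell\le1$, let $\Psi$ be the truncation to $[0,1]$ of
$$\frac{\Phi_1-\Phi_1(G_1(-\ell))}{\Phi_1(\gamma)-\Phi_1(G_1(-\ell))}.$$
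The denominator is at least $c\ell$, by Lemma 3(iii). With $v=G(d-s)$, define
$$F_s=(\Psi(u_1)-\Psi(v_1))^+,\qquad B(s)=\int_{A_1}|\nabla\Psi(v_1)|=\frac d{ds}\int F_s\quad\text{(a.e. }s).$$
By (6) and (7),
$$\int_{A_1}\big(|\nabla\Psi(u_1)|-\xi\cdot\nabla\Psi(u_1)\big)+\kappa\int F_s\le\frac{C\kappa M(s)}\ell. \tag{8}$$
Since $\int\xi\cdot\nabla F_s=-\int F_s\operatorname{div}\xi$, it follows that
$$\int_{A_1}|\nabla\Psi(u_1)|\le B(s)+C\kappa M(s)/\ell.$$

For $X\in\mathbb R^N$ we have $\big|X-|X|\xi\big|^2\le2|X|(|X|-\xi\cdot X)$. On $D$ this gives
$$|X'|/\varepsilon\le C|X|+\varepsilon^{-2}(|X|-\xi\cdot X).$$
Apply this to $\nabla\Psi(u_1)$ and $\nabla\Psi(v_1)$, and use (8) and $\kappa/\varepsilon^2\le C_0/\delta$. We obtain
$$\int_D\Big(\frac{|\nabla'F_s|}\varepsilon+|\partial_NF_s|+\frac{F_s}\delta\Big)\le C\Big(B(s)+\frac{M(s)}{\delta\ell}\Big).$$

Now $F_s=1$ on $\{u_1>\gamma,\ d<s-\ell\}\subset D$. Write $\mu=M/(\delta R^n)$. The Sobolev embedding $W^{1,1}\subset L^{N/n}$, in the variables $(x'/R,x_N/\delta)$, gives
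$$\mu(s-\ell)^{n/N}\le CR^{-n}\Big(B(s)+\frac{M(s)}{\delta\ell}\Big).$$
Given $-\delta\le s_1<s_2\le0$, write $s_2-s_1=2\tau\delta$ and take $\ell=\tau\min(1,\delta_0)$. Average over $s\in[s_2-\tau\delta,s_2]$. The integral of $B$ over this interval is at most $\int F_{s_2}\le CM(s_2)/\ell$, so
$$\mu(s_1)^{n/N}\le C\tau^{-2}\mu(s_2).$$
Thus $\mu_j=\mu(-\theta\delta(1-2^{-j}))$ satisfies $\mu_{j+1}\le(C\theta^{-2}4^j\mu_j)^{N/n}$. Once $\mu(0)$ is small, this forces $M(-\theta\delta)=0$. Then (7) gives $u\le G(d+\theta\delta)$, which implies the claim. ∎

Any component can play the role of $u_1$. Reversed statements follow by considering $-u(-x)$ and $H(-p)$.

## 4. Flatness at infinity

Let $u$ be as in Theorem 2. Shrink $Q$ to the smallest box that contains the range of $u$ and has wells as its corners $a,b$. Let $a=c^0<\dots<c^r=b$ be its wells.

**Lemma 6.** Every sequence $R\to\infty$ has a subsequence, with a unit vector $\nu$, along which $u(Rx)\to b$ locally uniformly on $\{\nu\cdot x>0\}$ and $u(Rx)\to a$ locally uniformly on $\{\nu\cdot x<0\}$.

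*Proof.* We use Baldo's compactness and $\Gamma$-convergence theorem for continuous potentials with finitely many zeros [B]. It applies to $H(\pi p)+\operatorname{dist}(p,Q)^2$, where $\pi$ is the projection onto $Q$.

By (3), a subsequence of $u(R\,\cdot)$ converges in $L^1_{\rm loc}$ to a $Z$-valued map $u_\infty$. This map locally minimizes the weighted area of its interfaces. The weight $\sigma(c,c')$ is the infimum of the energies of paths from $c$ to $c'$, over intervals of all lengths. As usual, local minimality follows by gluing a recovery sequence to $u(R\,\cdot)$ across a layer of width $1/R$. Averaging over layers makes the gluing cost $o(1)$.

If $c<c''<c'$ are wells, take the minimum and the maximum of a path with $c''$. By (2) and the triangle inequality, $\sigma(c,c')=\sigma(c,c'')+\sigma(c'',c')$. So the limiting functional is
$$\sum_k\sigma_k\operatorname{Per}(E_k),\qquad E_k=\{u_\infty\ge c^k\},\quad\sigma_k=\sigma(c^{k-1},c^k)>0.$$
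Each $E_k$ minimizes perimeter. Otherwise, replace it by a better set in the function $\sum_j\sigma_j1_{E_j}$. The coarea formula then gives a nested family of superlevel sets with smaller cost.

For $N\le7$, each $E_k$ is therefore trivial or a half-space [Si]. The same holds for $N=8$ and monotone $E_k$, by the following classical argument. A tangent cone at infinity is smooth off the origin. On its link, which is connected, the last component $\mathsf n_N\ge0$ of the normal solves $\Delta \mathsf n_N+|A|^2\mathsf n_N=0$. So either $A\equiv0$, or $\mathsf n_N\equiv0$ and the cone is a cylinder over a minimizing cone in $\mathbb R^7$. In both cases it is flat.

Next, suppose $\gamma$ is admissible and $(u_\infty)_1<\gamma$ a.e. in a ball $B$. Then eventually $u_1(R\,\cdot)<\gamma$ on the concentric ball of half the radius. To see this, apply Lemma 5 to the dilated ball $K=RB$, after a translation. If $\rho$ is its radius, take $\kappa=\Lambda/\rho$ with $\Lambda$ large, $\delta=1/\kappa$, and $\xi$ the radial unit field cut off near the centre. The same holds for every component, and with reversed inequalities.

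If $u_\infty\le c^{r-1}$ near the origin, this would give $u\le c^{r-1}$ everywhere, contrary to the choice of $Q$. So $\{u_\infty=b\}$ has positive measure in every ball about $0$, and similarly so does $\{u_\infty=a\}$. These disjoint sets must therefore be complementary half-spaces through $0$. The preceding paragraph gives locally uniform convergence. ∎

## 5. Proofs of Theorems 2 and 1

If $r=1$, take an arbitrary point as origin and set $\gamma^-=\gamma^+=u_1(0)$. If $r\ge2$, fix $\gamma^-\in(a_1,c^1_1)$ and $\gamma^+\in(c_1^{r-1},b_1)$.

Let $\delta(R)$ be the least $\delta\ge0$ for which some unit vector $\nu_R$ satisfies
$$u_1<\gamma^-\ \text{ on }B_R\cap\{\nu_R\cdot x<-\delta\},\qquad u_1>\gamma^+\ \text{ on }B_R\cap\{\nu_R\cdot x>\delta\}.$$
This function is nondecreasing, and $\delta(R)=o(R)$ by Lemma 6. We show that it vanishes identically. Suppose it does not.

### Step 1. Choice of scales

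Choose $R_k\ge k$ at which $\delta(R)/R$ is at least half its supremum over $[k,\infty)$. Write $R=R_k$, $\delta=\delta(R_k)$ and $\varepsilon=\delta/R$. Then $\varepsilon\to0$ and $\delta\to\delta_\infty\in(0,\infty]$. For each $k$, rotate so that $\nu_R=e_N$.

For $j\ge0$ we have $\delta(2^jR)\le2^{j+1}\delta$. Comparing the defining inequalities at consecutive scales gives $|\nu_{2^{j+1}R}-\nu_{2^jR}|\le C\varepsilon$. Hence, with $\omega(t)=C(1+t)^{3/2}$,
$$u_1(x)<\gamma^-\ \text{ if }x_N<-\delta\,\omega(|x|/R),\qquad u_1(x)>\gamma^+\ \text{ if }x_N>\delta\,\omega(|x|/R). \tag{9}$$
We use the coordinates $x=(Ry,\delta z)$, and pass to subsequences freely.

### Step 2. Test domains

A *test function* is $\zeta(y)=-|y|^2/2+\chi(y)$ with $\chi\in C_c^\infty(\mathbb R^n)$. Put $\rho=R^2/\delta$. Let $K$ be the ball $B_\rho(-\rho e_N)$ with its upper boundary replaced by
$$x_N=\sqrt{\rho^2-|x'|^2}-\rho+\delta\chi(x'/R).$$
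The perturbation has gradient $O(\varepsilon)$ and Hessian $O(1/\rho)$. So $d$ is smooth, with $|D^2d|\le C/\rho$, on $\{|d|<c\rho\}$. Cutting off $\nabla d$ at scale $\rho$ gives a test domain with $\kappa=\Lambda/\rho$, for a large constant $\Lambda=\Lambda(\zeta)$. Locally uniformly in $(y,z)$,
$$d/\delta\to z-\zeta(y),\qquad\rho\operatorname{div}\xi\to-\Delta\zeta(y),\qquad|\xi-e_N|=O(\varepsilon). \tag{10}$$

Let $\gamma\in\{\gamma^-,\gamma^+\}$. On $K$ we have $x_N/\delta\le C-\frac12(|x|/R)^2$. By (9), the set $\{u_1>\gamma\}\cap K$ stays bounded in the coordinates $(y,z)$. Hence (6) and (7), with $s=0$, give
$$\sum_i\int_{A_i}|\nabla u_i-w_i(u_i)\xi|^2\,dx\le C\kappa\delta R^n\le C\varepsilon^2R^n. \tag{11}$$

### Step 3. Limiting graphs

Let $g$ be the heteroclinic with $g_1(0)=\gamma$.

**Claim.** There is $h\in H^1_{\rm loc}(\mathbb R^n)$ with $|h(y)|\le\omega(|y|)$ such that, locally in measure in $(y,z)$,
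$$\{u_1>\gamma\}\to\{z>h(y)\},\qquad\{u_1<\gamma\}\to\{z<h(y)\}.$$
If $\delta_\infty<\infty$, then $r=1$ and $u(Ry,\delta z)\to g(\delta_\infty(z-h(y)))$ a.e.

Fix a smooth nondecreasing $\Psi$, going from $0$ to $1$, with $\Psi'$ compactly supported in $(g_1(-1),g_1(1))$. Put $f_k(y,z)=\Psi(u_1(Ry,\delta z))$. Fix $D=\{|y|<L,\ |z|<L'\}$, with $L'$ large in terms of $L$. Choose $\zeta$ so large on $B_L$ that $\zeta>\omega(L)$ there and eventually $d\le-1$ on $D$.

No well has its first coordinate in $[g_1(-1),g_1(1)]$. By (3), the part of $D$ where $u_1$ lies in this interval has $x$-volume $O(R^n)$. The part of $D$ where $\Psi'(u_1)\ne0$ lies in $A_1$, and there $c\le w_1(u_1)\le C$. So (10) and (11) give
$$\int_D\Psi'(u_1)\,dx\le CR^n,\qquad\int_D\Psi'(u_1)\,|\nabla u_1-w_1(u_1)e_N|^2\,dx\le C\varepsilon^2R^n.$$
By Cauchy–Schwarz, $f_k$ is bounded in $BV(D)$ and $\int_D(\partial_zf_k)^-\to0$. Thus $f_k\to f$ in $L^1(D)$, with $f$ nondecreasing in $z$. For $\varphi\in C_c^\infty(B_L)$, the same estimates give
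$$\Big|\int_D\varphi\,\nabla_yf_k\,dy\,dz\Big|^2\le\frac C{R^n}\int_D\varphi^2\Psi'(u_1)\,dx\le C\int_D\varphi^2\partial_zf_k\,dy\,dz+o(1)\le C\|\varphi\|_2^2+o(1).$$
Therefore $y\mapsto\int_{-L'}^{L'}f\,dz$ belongs to $H^1(B_L)$.

*Case $\delta_\infty=\infty$.* An $x$-volume $O(R^n)$ is negligible in the coordinates $(y,z)$. So $f=1_{\{z>h(y)\}}$, and the claim follows from (9) and a diagonal argument.

*Case $\delta_\infty<\infty$.* Take $\gamma=\gamma^+$, so that $g(+\infty)=b$. By (11) and Fubini, along a subsequence, for a.e. $y\in B_L$ and every $j$,
$$\int_{A_i\cap B_j((Ry,0))}|\nabla u_i-w_i(u_i)\xi|^2\,dx\to0.$$
We may also assume that $\int_{-L'}^{L'}f_k\,dz$ converges for a.e. $y$.

Fix such a $y$, and let $\bar u$ be any $C^1_{\rm loc}$ subsequential limit of $u((Ry,0)+\cdot)$. By (9) and SMP, $\bar u<b$. On the open set
$$O_i=\{\bar u_i>g_i(x_N-\delta_\infty\zeta(y))\},$$
the function $g_i^{-1}(\bar u_i)-x_N$ has zero gradient. So either $O_i$ is empty, or $\bar u_i\equiv g_i(x_N-t_i)$ with $t_i<\delta_\infty\zeta(y)$. By (9), $O_1$ is not empty. With $t$ the least of the $t_i$, SMP gives $\bar u=g(x_N-t)$.

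If $r\ge2$, then $g_1>c_1^{r-1}>\gamma^-$, which contradicts (9). So $r=1$, and $|t|\le\delta_\infty\omega(|y|)$. Since $L'$ is large,
$$\int_{-L'}^{L'}f(y,z)\,dz=\text{const}-t/\delta_\infty.$$
Thus $t$ does not depend on the choice of $\bar u$, and $h=t/\delta_\infty$ belongs to $H^1(B_L)$. This proves the claim.

Write $h^\pm$ for the function associated with $\gamma^\pm$. Then $h^+\ge h^-$ a.e. Lemma 5 and (10) now give:

**(∗)** If a test function satisfies $\zeta\le h^\pm$ a.e., then eventually $u_1<\gamma^\pm$ on any given compact subset of $\{z<\zeta(y)\}$.

### Step 4. The function $h^+$ is superharmonic

Take $\gamma=\gamma^+$, $h=h^+$ and any test function $\zeta$. Let $s=0$ and $S=\sum_i(\Phi_i(u_i)-\Phi_i(v_i))^+$. In the new coordinates, (7) implies
$$\int(\Lambda-\rho\operatorname{div}\xi)\,S\,dy\,dz\le\rho\lambda\int1_{\{u_1>\gamma,\ d<0\}}\,dy\,dz.$$
By Lemma 3(iv), the right side tends to $\Lambda\sigma\int(\zeta-h)^+dy$.

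Suppose $\delta_\infty=\infty$. On $\{h<z<\zeta\}$ we have $d\to-\infty$, and $u\to b$ in measure by (3). So, along a subsequence, $\liminf S\ge\sigma$ a.e. on this set.

Suppose $\delta_\infty<\infty$. Where $h<\zeta$, we have
$$S\to\int_{\delta_\infty(z-\zeta)}^{\delta_\infty(z-h)}|g'|^2\quad\text{a.e.},$$
and the integral of this limit in $z$ is $\sigma(\zeta-h)$.

In both cases, Fatou's lemma and (10) give
$$\sigma\int(\Lambda+\Delta\zeta)(\zeta-h)^+\le\Lambda\sigma\int(\zeta-h)^+.$$
Equivalently, $\int\nabla\zeta\cdot\nabla(\zeta-h)^+\ge0$. By approximation, this remains true for compactly supported $\chi\in H^1$.

Given $0\le\varphi\in C_c^\infty$, take
$$\zeta=\eta h-(1-\eta)|y|^2/2+t\varphi,\qquad t>0,$$
where $0\le\eta\le1$ is a cutoff equal to $1$ on a large ball. Since $h\ge-\omega(|y|)$, we have $(\zeta-h)^+=t\varphi$. Dividing by $t$ and letting $t\downarrow0$ gives $\int\nabla h\cdot\nabla\varphi\ge0$.

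So $h^+$ is superharmonic. Symmetrically, $h^-$ is subharmonic. We use their canonical semicontinuous representatives.

### Step 5. Conclusion

Suppose $h^+(0)>0$. By lower semicontinuity there is a test function $\zeta\le h^+$ with $\zeta(0)>0$. By (∗), eventually $u_1<\gamma^+$ on a fixed neighbourhood of $(y,z)=0$. If $r=1$, this contradicts $u_1(0)=\gamma^+$. If $r\ge2$, then $\delta\to\infty$, so $u_1<\gamma^+$ on all of $\mathbb R^N$, contradicting Lemma 6.

Hence $h^+(0)\le0$, and symmetrically $h^-(0)\ge0$. The nonnegative superharmonic function $h^+-h^-$ vanishes at $0$, and so vanishes identically. Thus $h^+=h^-$ is harmonic, vanishes at $0$, and has subquadratic growth. It is therefore a linear function $p\cdot y$.

Apply (∗) and its mirror image with test functions that agree with the limit graph on $B_2$. For $|z|>1$, use the definition of $\delta$. We find that, for large $k$ and throughout $B_R$,
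$$u_1<\gamma^-\ \text{ if }z<p\cdot y-\tfrac12,\qquad u_1>\gamma^+\ \text{ if }z>p\cdot y+\tfrac12.$$
Taking $\nu$ parallel to $(-\varepsilon p,1)$ gives $\delta(R)\le\delta(R)/2$, a contradiction.

So $\delta(\cdot)\equiv0$. By continuity of $u_1$, this forces $\gamma^-=\gamma^+$, that is, $r=1$. The origin was then arbitrary. Hence every level set of $u_1$ is a hyperplane separating smaller from larger values. Distinct level sets are disjoint, hence parallel. The same applies to each component, and Lemma 6 shows that the directions agree. Thus $u=g(\nu\cdot x)$ with $g$ a heteroclinic. **Theorem 2 follows.** ∎

### Proof of Theorem 1

The constants $a,b$ are limits of translates of $u$, so they are critical points of $H$. The facts about SMP and the faces of $Q$ in Section 2 therefore apply.

Let $w$ be a $Q$-valued minimizer in a ball, with boundary values $u$. By SMP, $a<w<b$ on the closed ball. So $u(\cdot+te_N)>w$ there for large $t$. Decrease $t$. A first contact at $t>0$ would be interior, contradicting SMP. Thus $w\le u$, and similarly $w\ge u$. Hence $u$ is a minimizer.

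Consequently $E(u;B_R(x))\le|B_R|\min_QH+CR^n$, uniformly in $x$. Letting $x_N\to\pm\infty$ and then $R\to\infty$ gives $H(a)=H(b)=\min_QH$. Normalize this value to be zero.

If $m=1$, extend $H|_Q$ by its quadratic Taylor polynomials at $a,b$ to a nonnegative $C^2$ function. Modica's theorem [M] says that, for such a potential, a bounded solution that attains a zero of $H$ is constant. So $Z=\{a,b\}$.

Thus (H) holds for every $m$. Theorem 2 gives $u=g(\nu\cdot x)$, and Lemmas 1 and 2 give the potentials. ∎

## 6. Proof of Theorem 3

We use barriers near the Simons cone, in the spirit of [BDG, PKW, LWW], and then adapt the continuity argument of Jerison and Monneau [JM].

Here $H_{ij}=-1$ for $i\ne j$, $H$ is even, and the only wells $\pm\mathbf 1$ are nondegenerate. By Lemmas 2 and 3 there is an odd heteroclinic $g$, and it converges exponentially. The operator $\mathcal L=\partial_t^2-D^2H(g)$ is self-adjoint and Fredholm on $L^2$. By Perron–Frobenius, its kernel is spanned by the positive even function $g'$. Hence there are odd, exponentially decaying solutions of
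$$\mathcal L\phi_1=tg',\quad\mathcal L\phi_2=t^3g',\quad\mathcal L\phi_3=t\phi_1'+\tfrac12D^3H(g)[\phi_1,\phi_1],\quad\mathcal L\phi_4=-\phi_1,$$
since each right side is odd.

We have $(D^2H(p)\mathbf 1)_i=iW''(p_i)\ge1$ on the two cubes $|p\mp\mathbf 1|_\infty\le\frac1{10}$. Fix $t_0$ such that $|g(t)-\mathbf 1|_\infty\le\frac1{20}$ for $t\ge t_0$.

### Step 1. Subsolutions in $\mathbb R^8$

For $X=(x,y)\in\mathbb R^4\times\mathbb R^4$, put
$$r=|X|,\qquad\beta=(|x|^2-|y|^2)/r^2,\qquad F=r^{7/2}\beta.$$
Let $k_j$ be the sum of the $j$th powers of the principal curvatures of the level sets of $F$. It is smooth off $0$ and homogeneous of degree $-j$. Direct computation gives
$$k_1=\operatorname{div}\frac{\nabla F}{|\nabla F|}=\frac{\beta\,(1+\frac{825}8\beta^2)}{r\,(4+\frac{33}4\beta^2)^{3/2}}.$$
On the cone $\beta=0$ the curvatures are $0$ and $\pm1/r$, the latter three times each. Hence $k_2=(6+O(\beta))r^{-2}$ and $k_3=O(\beta r^{-3})$.

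For large $\alpha$, let $\Sigma_\alpha=\{F=\alpha^{7/2}\}$. On it $r\ge\alpha$ and $k_1\asymp\beta/r=\alpha^{7/2}r^{-9/2}$. Let $t$ be the signed distance to $\Sigma_\alpha$, positive where $F>\alpha^{7/2}$. By homogeneity, Fermi coordinates are valid in a tube $|t|<cr$. Here and in the next formulas, $r$, $\beta$ and $k_j$ are evaluated at the foot point. In the tube,
$$\Delta=\partial_t^2+\big(k_1-tk_2+t^2k_3-t^3k_4+O(t^4r^{-5})\big)\partial_t+\Delta_t,$$
where $\Delta_t$ is the Laplacian of the parallel surface. Also $(\Delta_t-\Delta_0)k_2=O(|t|r^{-5})$. Set
$$w=g(t)+k_2\phi_1(t)+k_4\phi_2(t)+k_2^2\phi_3(t)+(\Delta_0k_2)\phi_4(t).$$
By the choice of the $\phi_j$,
$$\Delta w-\nabla H(w)=k_1g'+O(\beta r^{-3}+r^{-5})=k_1\,(g'+o(1)),$$
uniformly as $\alpha\to\infty$. Interpolate $w$ to $\pm\mathbf 1$ in the outer half of the tube, and extend it by these constants. The additional error is exponentially small in $r$.

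Put
$$v_\alpha=w-\eta\mathbf 1,\qquad\eta=\theta\alpha^{7/2}(\alpha^2+|X|^2)^{-9/4}.$$
Then $\eta\asymp\theta k_1$ in the tube, and $\Delta\eta=o(\eta)$. The subtraction adds $\eta\,(D^2H(w)\mathbf 1+o(1))$ to the residual. This is positive for $|t|\ge t_0$. For $|t|\le t_0$ it is dominated by $k_1g'$, if $\theta$ is fixed small enough.

So $v_\alpha$ is a strict subsolution on $\mathbb R^8$ for all $\alpha\ge\alpha_0$, if $\alpha_0$ is large. Then $\tilde v_\alpha(x,y)=-v_\alpha(y,x)$ is a strict supersolution.

### Step 2. A minimizer in $\mathbb R^8$

We claim that, for $\alpha_0$ large,
$$v_\alpha\le\mathbf 1,\qquad v_\alpha\le\tilde v_{\alpha'}\qquad(\alpha,\alpha'\ge\alpha_0). \tag{12}$$
Let $\tilde t>t$ be the signed distance to $\{F=-\alpha'^{7/2}\}$, positive towards larger $F$. Uniformly, $v_\alpha=g(t)+o(1)$ and $\tilde v_{\alpha'}=g(\tilde t)+o(1)$.

First consider the set $\{t\le t_0,\ \tilde t\ge-t_0\}$. The second inequality is clear there if $\tilde t-t\ge1$. Otherwise $t$ and $\tilde t$ are bounded. Put $\mathfrak b=(\alpha^{7/2}+\alpha'^{7/2})|X|^{-5/2}$. Since $|\nabla F|\le C|X|^{5/2}$, we have $\tilde t-t\ge c\mathfrak b$. Moreover
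$$v_\alpha=g(t)+6|X|^{-2}\phi_1(t)+o(\mathfrak b),$$
and $\tilde v_{\alpha'}$ has the same expansion in $\tilde t$. Since $g'>0$, the inequality follows.

On each of $\{t>t_0\}$ and $\{\tilde t<-t_0\}$, both barriers lie in the same cube. There $e=\max_i(v_\alpha-\tilde v_{\alpha'})_i^+$ is bounded, satisfies $\Delta e\ge e$ weakly, and vanishes on the boundary. So $e=0$. The same argument on $\{t>t_0\}$, with $\mathbf 1$ as supersolution, gives $v_\alpha\le\mathbf 1$. This proves (12).

On $\partial B_R$ prescribe the Lipschitz data $(-\mathbf 1)\vee\sup_{\alpha\ge\alpha_0}v_\alpha$. By (2) and compactness there is a largest $Q$-valued minimizer $U_R$ with these data. It is $O(4)\times O(4)$-invariant.

For very large $\alpha$, we have $v_\alpha<-\mathbf 1$ on $\overline{B_R}$. Decrease $\alpha$ to $\alpha_0$. Subtracting an arbitrarily small constant from the barriers excludes boundary contact. A strict subsolution cannot touch a solution from below at an interior point. So $v_{\alpha_0}\le U_R$, and by (12) likewise $U_R\le\tilde v_{\alpha_0}$.

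Letting $R\to\infty$ gives a nonconstant invariant minimizer $U$ in $\mathbb R^8$. By invariance it is not one-dimensional.

We also need a comparison property. If $w$ is a minimizer in $B_R$ and $w\ge U$ on $\partial B_R$, then $w\ge U$. Indeed, by (2), $w\wedge U$ extended by $U$ is a minimizer in $B_{2R}$, and it equals $U$ by SMP. The same holds with reversed inequalities.

### Step 3. A monotone minimizer in $\mathbb R^9$

Consider the cylinder $B_R\times(-L,L)$, with coordinates $(X,z)$. Prescribe $\pm\mathbf 1$ at $z=\pm L$, and Lipschitz lateral data increasing strictly in $z$ from $-\mathbf 1$ to $\mathbf 1$. Sliding in $z$, as in the proof of Theorem 1, shows that there is only one $Q$-valued solution. It is the minimizer, satisfies $\partial_zu>0$, and depends continuously on the data.

Let $\psi_L$ be the analogous solution on $[-L,L]$. It is odd and has bounded energy, so $\psi_L(z)\to\pm\mathbf 1$ when $L\to\infty$ and $z\to\pm\infty$. Evaluating its first integral at $z=L$ gives $|\psi_L'|^2\ge2H(\psi_L)$.

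For $0\le s\le1$, let $u^s$ be the solution with lateral data
$$(1-s)\,\psi_L(z)+s\Big[\Big(1-\frac{|z|}L\Big)U(X)+\frac zL\mathbf 1\Big].$$
It is invariant in $X$, by uniqueness. Define $z_s$ by $u^s_1(0,z_s)=U_1(0)$. It depends continuously on $s$.

Fix $R$ and $\tau\in(0,1)$, and let $L\to\infty$, with $s$ arbitrary. Any limit of $u^s(X,\tau L+z)$ is a monotone minimizer in $B_R\times\mathbb R$. Its lateral data are independent of $z$ and strictly above $U$. Its limit as $z\to-\infty$ is a minimizer in $B_R$, so it lies strictly above $U$, by comparison and SMP. The same argument applies at $-\tau L$. Hence $\max_s|z_s|=o(L)$.

It follows that any limit of $u^1(X,z_1+z)$ has lateral data $U$. Its limits as $z\to\pm\infty$ both equal $U$, so it is independent of $z$. Thus $\partial_zu^1(0,z_1)\to0$. On the other hand $u^0=\psi_L$, so
$$|\partial_zu^0(0,z_0)|^2\ge2H_*,\qquad H_*=\min\{H(p):p\in Q,\ p_1=U_1(0)\}>0.$$

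For each $R$, we can therefore choose $L\ge R$ and $s$ with $|z_s|\le L/2$ and $|\partial_zu^s(0,z_s)|^2=H_*$. Translate by $z_s$ and let $R\to\infty$. We obtain a minimizer $u$ in $\mathbb R^9$, invariant in $X$, with
$$\partial_zu\ge0,\qquad u_1(0)=U_1(0),\qquad|\partial_zu(0)|^2=H_*.$$
By SMP, $\partial_zu>0$.

If $u$ were one-dimensional, invariance would make it a function of $z$ alone. It would have finite one-dimensional energy by (3), and so $|\partial_zu(0)|^2=2H(u(0))\ge2H_*$. Hence $u$ is not one-dimensional.

### Step 4. The level sets differ

Suppose the components have common level sets. Then $u_j=\varphi_j(u_1)$, with $\varphi_j$ smooth and $\varphi_j'>0$. Moreover
$$\varphi_j''(u_1)|\nabla u_1|^2=H_j(u)-\varphi_j'(u_1)H_1(u).$$

Suppose some $\varphi_j''$ is nonzero on an interval. On that interval of levels, both $|\nabla u_1|$ and $\Delta u_1$ are functions of $u_1$. The components of these level sets are then complete, parallel isoparametric hypersurfaces. By the theorem of Levi-Civita and Segre [Se], each is a hyperplane, a sphere or a spherical cylinder. Since $\partial_zu_1>0$, they are hyperplanes. So $u$ is one-dimensional on an open set, and everywhere by analyticity. This is a contradiction.

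Hence $u_j=\alpha_ju_1+\beta_j$ with $\alpha_j>0$, and $H_j=\alpha_jH_1$ along the corresponding line. Comparing cubic and quadratic coefficients gives $j\alpha_j^2=1$ and $\beta_j=0$. This line contains neither well, so $\inf H(u)>0$, contradicting (3). Thus the components do not have common level sets.

Finally, suppose $\Delta u_i=f_i(u_i)$ for every $i$. Since
$$H_i(u)=iW'(u_i)+mu_i-\sum_ju_j,$$
the sum $\sum_ju_j$ is a function of each $u_i$. That function is strictly increasing, because $\partial_zu>0$. So the components would have common level sets, which we have excluded.

For $N>9$, add dummy variables. ∎
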